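# Frayed strands and the Gromov–Vaserstein problem for semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gromov–Vaserstein problem asks whether a null-homotopic holomorphic map from a Stein space to a complex semisimple group is a finite product of holomorphic maps to unipotent subgroups. The answer was known in types $A$ and $C$. We give a positive answer in all types, and show that $d+3$ factors suffice on a Stein manifold of dimension $d\geq 1$. For $SL_2$ this number is optimal in every dimension. The analytic input is that open Richardson varieties in Bott–Samelson cells are Oka manifolds, which we prove by fraying strands.

**Contents**

1. Background on Oka manifolds and Stein spaces
2. Braid matrices and factorisations
3. Frayed strands and the Oka property
4. Shortening factorisations
5. Lower bounds

### 0.1. Scientific context

A connected complex semisimple group $G$ is generated by two opposite maximal unipotent subgroups $U^-$ and $U$. Given a map $f:X\to G$, one can ask for a *factorisation of length $K$*,
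$$f=f_1f_2\cdots f_K,$$
where $f_j$ maps to $U^-$ for odd $j$ and to $U$ for even $j$. A map with a continuous factorisation is null-homotopic. Vaserstein [Vas88] proved the converse for $SL_n(\mathbb C)$ over finite-dimensional normal spaces, and Gromov [Gro89, 3.5.G] asked for a holomorphic version.

Ivarsson and Kutzschebauch [IK12a] solved this problem for $SL_n$ over finite-dimensional reduced Stein spaces. They treated $Sp_4$ with Løw [IKL23], and Schott [Sch22] treated $Sp_{2n}$. These proofs apply an Oka principle to a multiplication map, using complete vector fields found by explicit matrix calculations. To our knowledge, the problem has remained open for the other simple groups. We solve it for every $G$.

### 0.2. The number of factors

Let $K(G,d)$ be the least $K$ such that every null-homotopic holomorphic map to $G$ from a Stein manifold of dimension at most $d$ has a holomorphic factorisation of length $K$. The values $K(SL_2,1)=4$ and $K(SL_2,2)=5$ were found in [IK12b], and bounds in these two dimensions for higher rank appear in [HKS24]. For $d\geq3$, the bounds in [IK12a, Sch22] are not explicit. For $SL_n$ with $n$ large compared to $d$, stable range methods give small bounds [DV88].

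We prove, for every non-trivial $G$ and every $d\geq1$, that
$$1+\frac{d-1}{\dim U}\;\leq\; K(G,d)\;\leq\; d+3,\qquad\text{and}\qquad K(SL_2,d)=d+3.$$
Thus $d+3$ is the best bound valid for all groups. We do not determine $K(G,d)$ exactly in higher rank.

### 0.3. Frayed strands

Cheah [Che26] studies how a Bott–Samelson cell meets the other affine charts of a Bott–Samelson variety. Where one coordinate is non-zero, its braid matrix is the product of a lower triangular element, drawn as a *frayed strand*, and a Borel element. The first is carried leftwards through the word and the second rightwards. The coordinate then splits off as a direct factor, leaving the cell of a shorter word. Cheah uses this to construct Poisson-compatible cluster structures.

We use the same splitting in place of the vector field calculations. It covers each fibre of a multiplication map by Zariski open sets which are products of simpler fibres, and so proves the Oka property by induction. A second use of fraying removes the diagonal part of a factorisation at the cost of one factor. This is what makes our bound sharp.

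### 0.4. Structure of the paper

Sections 1 and 2 collect the analytic and group-theoretic background, and treat continuous maps. In Section 3, we show that open Richardson varieties are Oka (Theorem 3.4) and solve the Gromov–Vaserstein problem in all types (Theorem 3.7). In Section 4, we shorten factorisations one step at a time and obtain the bound $d+3$ (Theorem 4.4). In Section 5, we give polynomial maps $\mathbb C^d\to SL_2$ which need $d+3$ factors (Theorem 5.4), and a linear lower bound for every $G$ (Corollary 5.6).

### 0.5. Acknowledgements

The plan of finding a continuous factorisation and then applying an Oka principle comes from [Gro89, IK12a]. Fraying is taken from [Che26]. It is closely related to opening crossings [CGGS24] and, for longer subwords, to splicing [GKSS25]. The reduction to rank one is Tavgen's [Tav91], and was applied to holomorphic matrices in [HKS24]. The induction in Proposition 4.2 is modelled on James's filtration of $\Omega S^2$ [Jam55].

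## 1. Background on Oka manifolds and Stein spaces

### 1.1. Oka manifolds

All complex spaces are reduced, second countable and finite-dimensional.

**Definition 1.1.** A complex manifold $Y$ is *Oka* if every holomorphic map to $Y$ from a neighbourhood of a compact convex set in $\mathbb C^n$, for any $n$, can be approximated uniformly on that set by entire maps.

Products of Oka manifolds are Oka.

**Theorem 1.2.** *A connected complex manifold is Oka in each of the following cases.*

1. ([Gro89], see [For17, Chapter 5]) *Finitely many complete holomorphic vector fields span every tangent space.*
2. ([Kus21, Theorem 1.4]) *Every point has a Zariski open neighbourhood which is Oka.*

**Example 1.3.** By (1), the manifolds $\mathbb C$, $\mathbb C^*$ and
$$S=\{(z_1,z_2)\in\mathbb C^2\mid z_1z_2\neq1\}$$
are Oka. On $S$ we use $(z_1z_2-1)\partial_{z_1}$ and $(z_1z_2-1)\partial_{z_2}$. Their flows solve linear equations and multiply $z_1z_2-1$ by an exponential, so they are complete on $S$.

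**Theorem 1.4** ([For10], [For17, Theorem 5.4.4]). *Let $Z\to X$ be a holomorphic submersion onto a Stein space. Suppose that $X=X_0\supset\dots\supset X_m=\emptyset$ are closed analytic subsets with smooth differences. Suppose also that, over each component of each $X_j\setminus X_{j+1}$, the map is a holomorphic fibre bundle with Oka fibre. Then every continuous section is homotopic to a holomorphic section.*

### 1.2. Continuous sections

A space is $(-1)$-connected if it is non-empty. A map is $n$-connected if all its homotopy fibres are $(n-1)$-connected.

We use the following vanishing theorem [KS90, Theorem 10.3.8]. If $\mathcal F$ is a weakly $\mathbb C$-constructible sheaf of abelian groups on a Stein manifold, and its support has dimension at most $n$, then $H^j(\mathcal F)=0$ for $j>n$. The same holds on a Stein space, since it has a proper injective holomorphic map to an affine space [Nar60].

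**Lemma 1.5.** *Let $X$ be a Stein space of dimension at most $n$, and $A\subset X$ a closed analytic subset. Let $E\to X\setminus A$ be a Serre fibration with $(n-1)$-connected fibres. Any section over $V\setminus A$, for a neighbourhood $V$ of $A$, agrees near $A$ with a section over $X\setminus A$. In particular, $E$ has a section if $A=\emptyset$.*

*Proof.* Triangulate the pair $(X,A)$ [Łoj64] so finely that a closed regular neighbourhood $N$ of $A$ lies in $V$. Let $M$ be the closure of $X\setminus N$ and put $\partial=M\cap N$. We must extend a section from $\partial$ to $M$.

The case $n=0$ is clear. If $n=1$, no one-dimensional irreducible component of $X$ is compact. So $M$ deformation retracts onto the union of $\partial$ and a graph, and the section extends because the fibres are connected.

Let $n\geq2$. The fibres are simply connected, and the obstructions lie in $H^{j+1}(M,\partial;\mathcal L_j)$ for $j\geq n$. Here $\mathcal L_j$ is the local system on $X\setminus A$ formed by the $j$-th homotopy groups of the fibres. Let $\iota:X\setminus A\to X$ be the inclusion. As $N$ is a mapping cylinder neighbourhood of $A$, we have $H^*(N,\iota_!\mathcal L_j)=0$. Excision therefore gives
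$$H^{j+1}(M,\partial;\mathcal L_j)\cong H^{j+1}(X,\iota_!\mathcal L_j),$$
which vanishes since $j+1>n$. ∎

## 2. Braid matrices and factorisations

### 2.1. Notation and conventions

A null-homotopic map lifts to the universal cover of $G$, which has the same unipotent subgroups. We therefore take $G$ to be simply connected in all proofs.

Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups, $W$ the Weyl group, and $I$ the set indexing the simple roots. A pinning gives homomorphisms $\varphi_i:SL_2\to G$ for $i\in I$. We put
$$u_i(z)=\varphi_i\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad u_{-i}(z)=\varphi_i\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad \alpha_i^\vee(t)=\varphi_i\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\quad \dot s_i=\varphi_i\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Let $N_i^\pm$ be the unipotent radicals of the two minimal parabolic subgroups attached to $i$. Then $U=u_i(\mathbb C)\ltimes N_i^+$ and $U^-=u_{-i}(\mathbb C)\ltimes N_i^-$, and $\varphi_i(SL_2)$ normalises both $N_i^+$ and $N_i^-$.

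**Definition 2.1.** Put $B_i(z)=u_i(z)\dot s_i$. For a word $\beta=(i_1,\dots,i_\ell)$ and $z\in\mathbb C^\ell$, the *braid matrix* is $B_\beta(z)=B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell)$. For $v\in W$, the *open Richardson variety* is
$$Z^v_\beta=\{z\in\mathbb C^\ell\mid B_\beta(z)\in B^-\dot vB\}.$$

When non-empty, $Z^v_\beta$ is isomorphic to a braid variety, and it is smooth and irreducible of dimension $\ell-\ell(v)$ [Esc16, CGGLSS25].

If $\beta$ is a reduced word for $w$, then $B_\beta$ is an isomorphism from $\mathbb C^\ell$ onto $(U\cap\dot wU^-\dot w^{-1})\dot w$. This set depends only on $w$, so braid moves on a word induce isomorphisms of the varieties $Z^v_\beta$.

Direct multiplication in $SL_2$ gives the *fraying* and *twining* identities of [Che26]:
$$B_i(z)=u_{-i}(z^{-1})\,\alpha_i^\vee(z)\,u_i(-z^{-1})\qquad(z\neq0),\tag{2.1}$$
$$B_i(z)\,u_{-i}(c)=B_i(z-c).\tag{2.2}$$

### 2.2. Reduction to rank one

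Let $R$ be the ring $C(X)$ of continuous functions or the ring $\mathcal O(X)$ of holomorphic functions. Write $G(R)$ for the corresponding group of maps $X\to G$, and $E(G,R)$ for the subgroup generated by all $u_{\pm i}(R)$.

**Lemma 2.2.** *For $f\in G(R)$, the following are equivalent.*

1. *$f\in E(G,R)$.*
2. *$f$ has a factorisation over $R$.*
3. *$f=uB_\beta(z)b$ for some word $\beta$ of length $\ell$ and some $u\in U^-(R)$, $z\in R^\ell$, $b\in B(R)$.*

*Proof.* Clearly (1) implies (2). Assume (2), and let $w_0$ be the longest element of $W$. We have $U\dot w_0\cdot U\dot w_0=UU^-\dot w_0^2$, and $\dot w_0^2\in T$ normalises $U$ and $U^-$. Hence (3) holds with $\beta$ an even power of a reduced word for $w_0$.

The group $E(G,R)$ contains each $\dot s_i$. It therefore contains all root subgroups, and so $U(R)$ and $U^-(R)$. By (2.1) it contains $T(R)=\prod_i\alpha_i^\vee(R^\times)$. Thus (3) implies (1). ∎

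**Lemma 2.3** ([Tav91]). *If every element of $E(SL_2,R)$ has a factorisation of length $K$, then so does every element of $E(G,R)$.*

*Proof.* Let $P$ be the set of elements with a factorisation of length $K$, and fix $i\in I$. Decompose each factor using $N_i^\pm$, and move the rank one parts to the left. This gives
$$P=\varphi_i\bigl(E(SL_2,R)\bigr)\cdot N_i^-(R)N_i^+(R)N_i^-(R)\cdots,$$
with $K$ radical factors. So $P$ is stable under left multiplication by $u_{\pm i}(R)$ for every $i$. It also contains $1$. ∎

### 2.3. Continuous factorisations

**Theorem 2.4** ([Vas88, Theorem 4]). *For each $D$ there is a $K$ with the following property. Every null-homotopic continuous map to $SL_2(\mathbb C)$ from a normal topological space of dimension at most $D$ has a continuous factorisation of length $K$.*

**Proposition 2.5.** *Let $X$ be a locally compact, second countable Hausdorff space of finite dimension $D$. Every null-homotopic continuous map $f:X\to G$ has a continuous factorisation.*

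*Proof.* Choose a homotopy $F_s$ with $F_0=1$ and $F_1=f$. Suppose first that $X$ is compact. For a fine subdivision of $[0,1]$, each $F_{s_{j-1}}^{-1}F_{s_j}$ takes values in the open set $U^-TU$, and so lies in $E(G,C(X))$. Hence so does $f$. By Theorem 2.4 and Lemma 2.3, $f$ has a factorisation whose length $K$ depends only on $D$.

In general, choose a proper map $\rho:X\to[0,\infty)$. Choose a continuous $\chi:\mathbb R\to[0,1]$ which is $0$ within distance $\frac14$ of the even integers and $1$ within distance $\frac14$ of the odd integers. Put
$$g_s(x)=F_{s\chi(\rho(x))}(x),\qquad g_s'=g_s^{-1}F_s.$$
Then $f=g_1g_1'$ and $g_0=g_0'=1$. Moreover $g_s=1$ where $\rho$ is within $\frac14$ of an even integer, and $g'_s=1$ where it is within $\frac14$ of an odd integer. We treat $g_1$, as the argument for $g_1'$ is the same.

Let $O_n=\rho^{-1}(2n,2n+2)$ and $O_n'=\rho^{-1}(2n+\frac14,2n+\frac74)$. The restriction of $g_s$ to $O_n'$ extends by $1$ to the one-point compactification, which has dimension at most $D$. The compact case gives $g_1=f_1\cdots f_K$ on $O_n$, where each $f_j$ equals a constant $c_j$ outside $O_n'$ and $c_1\cdots c_K=1$.

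Choose $\lambda:X\to[0,1]$ with compact support in $O_n$ and equal to $1$ on $O_n'$. For unipotent $u$, write $u^\lambda=\exp(\lambda\log u)$. Checking inside and outside $O_n'$ separately, we find
$$g_1=f_1^\lambda\cdots f_K^\lambda\,c_K^{-\lambda}\cdots c_1^{-\lambda}\qquad\text{on }O_n.$$
These $2K$ factors equal $1$ outside a compact subset of $O_n$. The sets $O_n$ are disjoint and locally finite, so the factors patch together over $X$. ∎

## 3. Frayed strands and the Oka property

### 3.1. Moving triangular factors through a word

**Lemma 3.1.** *Let $\beta$ be a word of length $\ell$.*

1. *There is an automorphism $(z,u)\mapsto(z',u)$ of the variety $\mathbb C^\ell\times U^-$ such that $B_\beta(z)u\in U^-B_\beta(z')$.*
2. *There is an automorphism $(z,b)\mapsto(z'',b)$ of the variety $\mathbb C^\ell\times B$ such that $bB_\beta(z)\in B_\beta(z'')B$, and $z''=z$ when $b=1$.*

*Proof.* Write $u=u_{-i}(c)n$ with $n\in N_i^-$. By (2.2),
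$$B_i(z)u=B_i(z-c)n=n'B_i(z-c)\qquad\text{with }n'\in N_i^-.$$
Apply this to the letters of $\beta$ from right to left. Then $z_k'-z_k$ is a regular function of $u,z_{k+1},\dots,z_\ell$. The substitution is triangular and hence invertible, which proves (1).

Write $b=t\,u_i(c)n$ with $t\in T$ and $n\in N_i^+$. Then
$$bB_i(z)=B_i\bigl(\alpha_i(t)(z+c)\bigr)\,s_i(t)\,n'\qquad\text{with }n'\in N_i^+.$$
Apply this from left to right. Then $z_k''$ is $z_k$ times a character of $b$, plus a regular function of $b,z_1,\dots,z_{k-1}$. This proves (2). ∎

**Proposition 3.2.** *Let $\beta=\beta_1\gamma\beta_2$, with corresponding coordinates $(x,w,y)$. The Zariski open subset of $Z^v_\beta$ on which $w\in Z^e_\gamma$ is isomorphic to $Z^e_\gamma\times Z^v_{\beta_1\beta_2}$.*

*Proof.* On $Z_\gamma^e$ we have $B_\gamma(w)=u(w)b(w)$, for regular maps $u$ to $U^-$ and $b$ to $B$. Move $u(w)$ leftwards through $\beta_1$ and $b(w)$ rightwards through $\beta_2$. By Lemma 3.1, this defines an automorphism $(x,w,y)\mapsto(x',w,y'')$ of the set $\{w\in Z^e_\gamma\}$, and
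$$B_\beta(x,w,y)\in U^-B_{\beta_1\beta_2}(x',y'')B.$$
So $(x,w,y)\in Z^v_\beta$ exactly when $(x',y'')\in Z^v_{\beta_1\beta_2}$. ∎

**Example 3.3.** An element $\varphi_i(g)$ lies in $U^-B$ exactly when $g_{11}\neq0$. Hence $Z^e_{(i)}=\mathbb C^*$, and $Z^e_{(i,i)}$ is the surface $S$ of Example 1.3. The variety $Z^e_{(i,i,i)}$ is the non-vanishing locus of
$$z_1z_2z_3-z_1-z_3=z_1\bigl((z_2-z_1^{-1})z_3-1\bigr)=(z_1z_2-1)\Bigl(z_3-\frac{z_1}{z_1z_2-1}\Bigr).$$
The two factorisations identify the open subsets $\{z_1\neq0\}$ and $\{z_1z_2\neq1\}$ with $\mathbb C^*\times S$ and $S\times\mathbb C^*$. These two subsets cover the variety.

### 3.2. Open Richardson varieties are Oka

**Theorem 3.4.** *Every non-empty $Z^v_\beta$ is an Oka manifold.*

*Proof.* We use induction on the length of $\beta$. By Proposition 3.2 and Example 3.3, each subset $\{z_k\neq0\}$ of $Z^v_\beta$ is the product of $\mathbb C^*$ with the variety of a shorter word. It is therefore Oka or empty.

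Suppose that $\beta$ is a reduced word for $w$, possibly the empty word. If $v=w$, then $Z^v_\beta$ is a point. Otherwise $0\notin Z^v_\beta$, because $B_\beta(0)=\dot w$. The subsets $\{z_k\neq0\}$ then cover $Z^v_\beta$, and Theorem 1.2(2) applies.

Suppose that $\beta$ is not reduced. After braid moves, we may assume that $i_k=i_{k+1}$ for some $k$. The subset $\{z_kz_{k+1}\neq1\}$ is the product of $S$ with the variety of a shorter word, so it is Oka or empty. Together with $\{z_k\neq0\}$ it covers $Z^v_\beta$, and Theorem 1.2(2) applies again. ∎

### 3.3. An Oka principle for braid matrices

For a word $\beta$ of length $\ell$, define
$$p_\beta:U^-\times\mathbb C^\ell\to G/B,\qquad(u,z)\mapsto uB_\beta(z)B.$$

**Lemma 3.5.** *The map $p_\beta$ is a submersion. Over each cell $C_v=B^-\dot vB/B$ it is a trivial bundle, whose fibre is the product of $Z^v_\beta$ with an affine space.*

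*Proof.* Put $m(z)=B_\beta(z)B$. By Lemma 3.1(2), the image of $dm_z$ contains the tangent space to the $B$-orbit of $m(z)$. Since $\operatorname{Lie}U^-+\operatorname{Lie}B=\operatorname{Lie}G$, the map $p_\beta$ is a submersion at $(1,z)$. It is $U^-$-equivariant, so it is a submersion everywhere.

Choose a morphism $\tau:C_v\to U^-$ with $\tau(x)\dot vB=x$. The stabiliser $U_v^-$ of $\dot vB$ in $U^-$ is an affine space. The map
$$C_v\times U_v^-\times Z^v_\beta\to p_\beta^{-1}(C_v),\qquad(x,n,z)\mapsto\bigl(\tau(x)\,n\,\tau(m(z))^{-1},\,z\bigr)$$
is an isomorphism over $C_v$. ∎

**Theorem 3.6.** *Let $X$ be a Stein space, $f:X\to G$ a holomorphic map, and $\beta$ a word. If the equation*
$$f=u\,B_\beta(z)\,b$$
*has a continuous solution $(u,z,b):X\to U^-\times\mathbb C^\ell\times B$, then it has a holomorphic solution.*

*Proof.* The factor $b$ is determined by $u$ and $z$. So solutions are the sections of the pullback of $p_\beta$ along the map $X\to G/B$ induced by $f$.

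This pullback is a holomorphic submersion, and it is surjective since it has a continuous section. Stratify $X$ by the preimages of the cells $C_v$, and refine so that the strata are smooth. By Lemma 3.5 and Theorem 3.4, the pullback is a bundle with Oka fibre over each component of each stratum. Theorem 1.4 gives a holomorphic section. ∎

**Theorem 3.7.** *Let $G$ be a connected complex semisimple group and $X$ a finite-dimensional reduced Stein space. A holomorphic map $X\to G$ has a holomorphic factorisation if and only if it is null-homotopic.*

*Proof.* A map with a factorisation is null-homotopic because $U$ and $U^-$ are contractible. Conversely, a null-homotopic $f$ has a continuous factorisation by Proposition 2.5. By Lemma 2.2, the equation of Theorem 3.6 has a continuous solution for some $\beta$. It then has a holomorphic solution, and Lemma 2.2 gives a holomorphic factorisation. ∎

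## 4. Shortening factorisations

By Lemma 2.3, it remains to bound the length for $SL_2$, where $G/B=\mathbb P^1$.

### 4.1. Chains in the projective line

**Definition 4.1.** A *chain of length $k$ from $a$ to $y$* is a sequence $a=x_0,x_1,\dots,x_k=y$ in $\mathbb P^1$ whose consecutive terms are distinct. The intermediate terms form an open set $C_k(a,y)\subseteq(\mathbb P^1)^{k-1}$.

For $b\neq a$, we identify $C_k(a,y)$ with the subspace $\{x_1=a\}$ of $C_{k+1}(b,y)$.

**Proposition 4.2.** *Let $k\geq1$ and $a\neq b$. The inclusion $C_k(a,y)\subset C_{k+1}(b,y)$ is*

1. *a homotopy equivalence if $y=b$,*
2. *$(k-1)$-connected if $y\notin\{a,b\}$,*
3. *$(k-2)$-connected if $y=a$.*

*Proof.* If $y=b$, the translations fixing $b$ trivialise the projection $x_1:C_{k+1}(b,b)\to\mathbb P^1\setminus\{b\}$. This proves (1).

For (2) and (3), use a Möbius transformation to arrange that $b=0$ and $y=\infty$, with $a=1$ or $a=\infty$ respectively. We use induction on $k$. For $k=1$, we have $C_2(0,\infty)=\mathbb C^*$, and the subspaces are a point and the empty set.

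Let $k\geq2$. Cover $C=C_{k+1}(0,\infty)$ by the open sets
$$O_1=\{x_1\neq\infty\},\qquad O_2=\{|x_2|<|x_1|\leq\infty\}.$$
Put $V=\{x_1=1\}=C_k(1,\infty)$ and $V'=V\cap O_2$. Dividing all terms by $x_1$ gives
$$(O_1,\,O_1\cap O_2)\cong\mathbb C^*\times(V,V').$$
Subtracting $x_2$ from all later terms gives
$$O_2\cong\{(x_1,x_2)\mid|x_2|<|x_1|\leq\infty\}\times C_{k-1}(0,\infty).$$
The first factor here is contractible, and so are its slices $x_1=1$ and $x_1=\infty$. Hence the inclusions
$$C_{k-1}(0,\infty)\subset V'\subset O_2\qquad\text{and}\qquad C_k(\infty,\infty)\subset O_2$$
are homotopy equivalences. By the inductive hypothesis, the pair $(V,V')$ is $(k-2)$-connected. Up to homotopy, it therefore has relative cells only in dimensions at least $k-1$.

The space $C$ is the homotopy pushout of $\mathbb C^*\times V\leftarrow\mathbb C^*\times V'\to O_2$. It is obtained from $V\cup_{V'}O_2\simeq V$ by attaching the relative cells of the product of pairs $(\mathbb C^*,1)\times(V,V')$. These have dimension at least $k$, which proves (2).

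Up to the equivalences above, the inclusion in (3) is the composite $V'\subset V\subset C$. This is $(k-2)$-connected. ∎

### 4.2. Removing one step

A *continuous chain* from a point $a$ to a map $y:X\to\mathbb P^1$ is a continuous family of chains from $a$ to $y(p)$, for $p\in X$.

**Proposition 4.3.** *Let $X$ be a Stein space of dimension at most $d$, where $d\geq1$, and let $y:X\to\mathbb P^1$ be holomorphic. Let $a\neq b$ and $k\geq d+1$, and assume that $\dim y^{-1}(a)\leq k-2$. If there is a continuous chain of length $k+1$ from $b$ to $y$, then there is one of length $k$ from $a$ to $y$.*

*Proof.* Let $\sigma:X\to(\mathbb P^1)^k$ be the given chain. For $p\in X$, let $E_p$ be the space of paths in $C_{k+1}(b,y(p))$ that start at $\sigma(p)$ and end in $C_k(a,y(p))$. These form a subspace $E$ of $X\times\operatorname{Map}([0,1],(\mathbb P^1)^k)$. It suffices to find a section of $E\to X$ and take its endpoint.

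Put $A=y^{-1}(\{a,b\})$. The torus fixing $a$ and $b$ acts simply transitively on the other points of $\mathbb P^1$, and trivialises the pair of chain spaces there. So $E$ is a fibration over $X\setminus A$. It is also a fibration over each of $y^{-1}(a)$ and $y^{-1}(b)$. By Proposition 4.2, the fibres over these three sets are respectively $(k-2)$-connected, $(k-3)$-connected and weakly contractible.

Apply Lemma 1.5 to the Stein spaces $y^{-1}(a)$ and $y^{-1}(b)$. This gives a section over $A$, which is a homotopy $A\times[0,1]\to(\mathbb P^1)^k$.

Since $\mathbb P^1$ is an absolute neighbourhood retract, the final map of this homotopy extends to a neighbourhood of $A$ with first coordinate still equal to $a$. For the same reason, the homotopy extends to a smaller neighbourhood as a homotopy from $\sigma$ to this extension. The chain conditions are open, so after shrinking again we have a section of $E$ near $A$.

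Finally, $k-2\geq d-1$. Hence Lemma 1.5 extends this section over $X\setminus A$, without changing it near $A$. ∎

### 4.3. The upper bound

**Theorem 4.4.** *Let $G$ be a connected complex semisimple group, and $X$ a reduced Stein space of dimension at most $d$, where $d\geq1$. Every null-homotopic holomorphic map $X\to G$ has a holomorphic factorisation of length $d+4$. If each connected component of $X$ is irreducible, for example if $X$ is a manifold, then it has one of length $d+3$.*

*Proof.* By Theorem 3.7 and Lemma 2.3, we may assume that $G=SL_2$ and $f\in E(SL_2,\mathcal O(X))$. For the second claim we may work on one component, and so assume that $X$ is irreducible. Put $m=d+1$ in that case, and $m=d+2$ in general. We construct a factorisation of length $m+2$.

Write $\dot s=\dot s_1$, and put $g=f\dot s^m$ and $y=gB:X\to\mathbb P^1$. The assignment
$$x_0=\dot sB,\qquad x_j=uB_1(z_1)\cdots B_1(z_{j-1})B\quad(1\leq j\leq k)$$
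identifies $U^-\times\mathbb C^{k-1}$ with the space of chains of length $k$ starting at $\dot sB$. By Lemma 2.2, there is a continuous chain of some length from $\dot sB$ to $y$.

We claim that there is one of length $m$. If $y$ is constant, take a constant chain, which exists as $m\geq2$. Otherwise every fibre of $y$ has dimension at most $m-2$, so Proposition 4.3 applies to all $k\geq m$ and all $a\neq b$. Prepend constants until the length is at least $m+2$. Then shorten repeatedly, choosing the successive starting points so that the last one is $\dot sB$. This proves the claim.

Theorem 3.6 now gives holomorphic maps with
$$g=u\,B_1(z_1)\cdots B_1(z_{m-1})\,\alpha_1^\vee(t)\,u',\qquad u\in U^-,\quad t\in\mathbb C^*,\quad u'\in U.$$
By (2.1), we have $\alpha_1^\vee(t)=u_{-1}(-t^{-1})B_1(t)u_1(t^{-1})$. The lower triangular factor is absorbed by the preceding letter, by (2.2). Hence
$$g=u\,B_1(w_1)\cdots B_1(w_m)\,u'',\qquad w=(z_1,\dots,z_{m-2},\,z_{m-1}+t^{-1},\,t),$$
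with $u''\in U$ holomorphic. Therefore
$$f=u\cdot\prod_{j=1}^m\bigl(\dot s^{\,j-1}u_1(w_j)\dot s^{\,1-j}\bigr)\cdot\bigl(\dot s^mu''\dot s^{-m}\bigr).$$
These $m+2$ factors lie alternately in $U^-$ and $U$. ∎

*Remark 4.5.* We do not know whether reducible spaces ever require the extra factor.

## 5. Lower bounds

### 5.1. A class of degree two

Cohomology is taken with rational coefficients. Let $G^\circ=U^-TU$, and fix a class $\theta\in H^3(G,G^\circ)$.

**Definition 5.1.** Let $X$ be contractible and $f:X\to G$ continuous. We define $\alpha_f\in H^2(f^{-1}G^\circ)$ to be the class corresponding to $f^*\theta$ under the connecting isomorphism $H^2(f^{-1}G^\circ)\cong H^3(X,f^{-1}G^\circ)$.

For a map $\phi$ between contractible spaces, we have $\alpha_{f\circ\phi}=\phi^*\alpha_f$. Applying this to $X\times[0,1]$ gives homotopy invariance. That is, for $\sigma:\Sigma\to f^{-1}G^\circ$, the class $\sigma^*\alpha_f$ is unchanged by homotopies of $f$ and $\sigma$ during which $f\circ\sigma$ stays in $G^\circ$.

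Until Corollary 5.6, let $G=SL_2$, so that $G^\circ=\{g_{11}\neq0\}$. The complement of $G^\circ$ is a smooth hypersurface, and $g_{12}$ gives a homotopy equivalence from it to $\mathbb C^*$. By the Thom isomorphism, $H^3(G,G^\circ)\cong\mathbb Q$. We take $\theta\neq0$.

Put
$$M(z,w)=\begin{pmatrix}1+zw&z\\w&1\end{pmatrix},\qquad h_t=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}.$$
For $n\geq0$ and real $t\geq1$, define a polynomial map $\mathbb C^{2n}\to SL_2$ by
$$F_t=h_t\,M(z_1,w_1)\,h_t\cdots M(z_n,w_n)\,h_t.$$

**Lemma 5.2.** *There is a map $\sigma:(S^2)^n\to\mathbb C^{2n}$ such that $|(F_t\circ\sigma)_{11}|\to\infty$ uniformly as $t\to\infty$, and $(\sigma^*\alpha_{F_t})^n\neq0$ for large $t$.*

*Proof.* The map $M$ is transverse to $\{g_{11}=0\}$. The preimage of this hypersurface is $\{zw=-1\}$, on which $M_{12}=z$ is an isomorphism to $\mathbb C^*$. Naturality of the Thom isomorphism shows that $\alpha_M\neq0$ on $S'=\{1+zw\neq0\}$.

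The surface $S'$ contains a Zariski open torus, with coordinates $z$ and $1+zw$. So $\pi_1(S')$ is abelian, and equals $H_1(S';\mathbb Z)=\mathbb Z$. By Hopf's theorem, the Hurewicz map $\pi_2(S')\to H_2(S';\mathbb Z)$ is surjective. We can thus choose $\sigma_0:S^2\to S'$, based at the origin, with $\sigma_0^*\alpha_M\neq0$. Let $\sigma=\sigma_0\times\dots\times\sigma_0$.

As $t\to\infty$, the function $t^{-n-1}(F_t)_{11}$ converges uniformly on compact sets to $\prod_j(1+z_jw_j)$. This proves the first assertion.

On the $j$-th coordinate plane $\mathbb C^2$, the map $F_t$ equals $h_t^{\,j}Mh_t^{\,n+1-j}$. Letting $t$ decrease to $1$ shows that $\sigma^*\alpha_{F_t}$ restricts to $\sigma_0^*\alpha_M$ on the $j$-th sphere. A class of degree two on $(S^2)^n$ which is non-zero on every factor has non-zero $n$-th power. ∎

**Lemma 5.3.** *For each $n\geq0$ there is a number $r>0$ with the following property. Let $X$ be contractible, and let $f:X\to SL_2$ have a continuous factorisation of length $2n+2$. If $\sigma:(S^2)^n\to X$ satisfies $|(f\circ\sigma)_{11}|>r$, then $(\sigma^*\alpha_f)^n=0$.*

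*Proof.* Write $f=\mu\circ\phi$, where $\mu:\mathbb C^{2n+2}\to SL_2$ multiplies the factors. The entry $\mu_{11}$ is a polynomial $Q$ in the $2n$ middle coordinates only. If $n=0$, then $Q=1$, and for $r=1$ there is no such $\sigma$.

Let $n\geq1$. For large $r$, the map $Q:\mathbb C^{2n}\to\mathbb C$ is a locally trivial fibration with smooth fibres over $\{|c|>r\}$ [Ver76, Corollaire 5.1]. Since $(S^2)^n$ is simply connected, $Q\circ\phi\circ\sigma$ is null-homotopic in $\{|c|>r\}$. Lifting the homotopy moves $\phi\circ\sigma$, inside $\mu^{-1}G^\circ$, into $Q^{-1}(c)\times\mathbb C^2$ for a single value $c$.

The variety $Q^{-1}(c)$ is smooth and affine of dimension $2n-1$, so its $H^{2n}$ vanishes. Hence $(\sigma^*\alpha_f)^n=(\phi\circ\sigma)^*\alpha_\mu^n=0$. ∎

### 5.2. Sharpness

**Theorem 5.4.** *For every $d\geq1$, there is a polynomial map $\mathbb C^d\to SL_2$ with no continuous factorisation of length $d+2$. Consequently $K(SL_2,d)=d+3$.*

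*Proof.* Let $n=\lfloor d/2\rfloor$, take $\sigma$ from Lemma 5.2, and fix a large $t$. If $d=2n$, then Lemmas 5.2 and 5.3 show that $F_t$ has no continuous factorisation of length $2n+2$.

If $d=2n+1$, let $f=F_t\cdot u_1(v)$, where $v$ is the additional coordinate. Extend $\sigma$ to a map $\sigma':(S^2)^n\to\mathbb C^d$ by setting $v=-(F_t)_{12}/(F_t)_{11}$. Then $f\circ\sigma'$ is lower triangular. Since $f_{11}=(F_t)_{11}$ is independent of $v$, we have $\sigma'^*\alpha_f=\sigma^*\alpha_{F_t}$.

Suppose that $f$ has a continuous factorisation of length $2n+3$. Its last factor $u$ is lower triangular, and $f'=fu^{-1}$ has a factorisation of length $2n+2$. The homotopy $fu^{-s}$, for $0\leq s\leq1$, does not change the $(1,1)$ entry along $\sigma'$. Therefore $|(f'\circ\sigma')_{11}|>r$ and $(\sigma'^*\alpha_{f'})^n\neq0$, which contradicts Lemma 5.3.

Shorter factorisations can be padded with identity factors, and every map from $\mathbb C^d$ is null-homotopic. So $K(SL_2,d)\geq d+3$, and Theorem 4.4 gives equality. ∎

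**Example 5.5.** For $d=2$ the obstruction can be seen directly. Let
$$f(z,w)=\begin{pmatrix}-1-zw&z\\w&-1\end{pmatrix}.$$
A factorisation of length four with middle coordinates $p,q$ has $f_{11}=1+pq$, and has $f_{12}=p$ wherever $f_{11}=0$. On the disc $\{w=-\bar z,\ |z|\leq1\}$ we get $pq=|z|^2-2\neq0$, while $p=z$ on its boundary. No continuous function $p$ has both properties.

**Corollary 5.6.** *For every non-trivial connected complex semisimple group $G$ and every $d\geq1$,*
$$1+\frac{d-1}{\dim U}\leq K(G,d)\leq d+3.$$

*Proof.* The upper bound is Theorem 4.4. For the lower bound, note that $G^\circ\simeq T$. The inclusion $T\to G$ is null-homotopic, being a product of cocharacters in a simply connected group. So $H^3(G,G^\circ)\to H^3(G)$ is surjective.

For $i\in I$, the Cartan $3$-form pulls back non-trivially along $\varphi_i$. We can therefore choose $\theta\in H^3(G,G^\circ)$ with $\varphi_i^*\theta\neq0$. Put $n=\lfloor d/2\rfloor$ and $f=\varphi_i\circ F_t$ for large $t$. By Lemma 5.2, $(\sigma^*\alpha_f)^n\neq0$.

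Let $K$ be the least even integer with $K\geq K(G,d)$, and let $\mu$ be the map multiplying $K$ factors. Then $f$ factors through $\mu$, so $H^{2n}(\mu^{-1}G^\circ)\neq0$. The first and last factors do not affect membership of $G^\circ$. Hence $\mu^{-1}G^\circ$ is homotopy equivalent to a smooth affine variety of dimension $(K-2)\dim U$. It follows that $(K-2)\dim U\geq2n\geq d-1$. Since $K(G,d)\geq K-1$, the lower bound follows. ∎
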